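\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\Large\bf The Horowitz--Myers Inequality for\\[2pt] Four-Manifolds of Arbitrary Topology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize\tableofcontents}

\section{Introduction}

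Horowitz and Myers \cite{HM} conjectured that the AdS soliton has the least energy among all four-manifolds with scalar curvature $-12$ and the same rectangular torus at infinity. Brendle and Hung \cite{BH1} proved this when two of the three circle coordinates of the torus extend over the interior. Here we remove that assumption. Our argument resembles Lohkamp's splittings with boundary \cite{L}: what obstructs a dimensional descent is cut away, in exchange for a curvature inequality which all later minimal hypersurfaces inherit.

\subsection{Statement and Discussion of Results}

Let $(T,\gamma)$ be a flat torus of volume $|T|$. On $[t_0,\infty)\times T$ we set $r=e^t$ and $\bar g=dt^2+r^2\gamma$. We write $O(r^{-k})$ for a tensor which, together with each of its $\bar g$-covariant derivatives, has $\bar g$-norm at most a constant times $r^{-k}$. A \textbf{toroidal end} of $(M^n,g)$ is an end of this form with $g=\bar g+O(r^{-n})$. Its \textbf{energy} is
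\[
E=\frac1{8\pi}\lim_{R\to\infty}\int_{T_R}R\,(n-1-H)\,dA ,
\]
where $H$ is the mean curvature of $T_R=\{r=R\}$. The limit exists if $\scal\ge-n(n-1)$, see Ch.~\ref{spaces}. The systole $\sys T$ is the length of a shortest closed geodesic.

\medskip\noindent
\textbf{Theorem 1}\ {\itshape Let $(M^4,g)$ be \textbf{any} complete manifold with $\scal\ge-12$ and a toroidal end, whose torus is a Riemannian product $T=S^1\times T^2$. Then}
\[
E\ \ge\ -\frac{|T|}{16\pi}\Big(\frac{\pi}{\sys T}\Big)^4 .
\]

The right hand side is the energy of the AdS soliton in which a shortest circle is contractible. The manifold need not be orientable or spin, and it may have further ends of any kind. The constant is sharp even among simply connected manifolds. Indeed, after making the curvature inequality strict on the soliton $\R^2\times T^2$ (Lemma~\ref{initial}), one can kill its fundamental group by surgeries of codimension three \cite{GL}.

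\medskip\noindent
\textbf{Earlier Work}\ In \cite{BH1} the inequality is proved for $3\le n\le7$, provided a projection $T\to T^{n-2}$ extends to $M$. Rigidity in that setting is proved in \cite{BH2}. The extension supplies the homology classes for $n-2$ successive minimal hypersurfaces. When $n=3$, duality provides such a class. When $n=4$ there may be none, and then the descent cannot start.

\medskip\noindent
\textbf{Variations and Extensions}\ In higher dimensions we need two extendable circles fewer than \cite{BH1}, and there is no upper bound on $n$.

\medskip\noindent
\textbf{Theorem 2}\ {\itshape Let $(M^n,g)$, $n\ge4$, be complete with $\scal\ge-n(n-1)$ and a toroidal end. Let $T^3\subset T$ be a subtorus which is a Riemannian product $S^1\times T^2$. If the projection of the end to $T/T^3$ extends continuously to $M$, then}
\[
E\ \ge\ -\frac{|T|}{16\pi}\Big(\frac{4\pi}{n\sigma}\Big)^n,\qquad \sigma=\sys T^3 .
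\]

Theorem 1 is the case $n=4$, where $T/T^3$ is a point. If $T^3$ is not a product, our proof gives the same inequality with $\sigma=\min\{\beta,\sys T^2\}$. Here $T^2\subset T^3$ is any subtorus and $\beta$ is the length of the circle $T^3/T^2$. We do not treat the equality case or data that are not time symmetric. For $n\ge5$ we do not know how to remove the remaining topological assumption.

\subsection{Overview of the Argument}

\textbf{Basic Strategy}\ A circle coordinate $\theta$ of the end extends to $M$ with singularities in codimension two. We do not try to remove them. We cut $M^4$ along minimal hypersurfaces, asymptotic to level sets of $\theta$, into many thin \textbf{sectors}. For the soliton with contractible $\theta$-circle these are wedges around the axis, and their opening angles add up to $2\pi$. In general there is no axis. Instead, the boundary of a sector carries a function $\alpha$ which imitates the direction of the normal and satisfies $H\ge|d\alpha|$. A capillary hypersurface whose contact angle is prescribed by $\alpha$ splits a sector into two, and the two parts share the opening angle.

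An intersection argument shows that the number of sectors in which both remaining circles bound is at most $2b_2+2$, however fine the subdivision. In every other sector the descent can be carried out and gives the sharp bound. The exceptional sectors satisfy a weaker bound, which suffices as their total width tends to zero.

\medskip\noindent
\textbf{Dimensions $\boldsymbol{\ge5}$}\ We first descend along the $n-4$ extendable circles. The hypersurfaces can now be singular. As in \cite{L}, we shield the singular set by conformal bumps, placed at all scales along a self-similar cover. The bumps do not respect the sharp curvature inequality, but they create positivity for a weaker one. We therefore carry the maximum of two curvature expressions through the descent.

\medskip\noindent
\textbf{Sources of the Techniques}\ Our bumps push the singular set to infinite distance, as in \cite{BHH,BW,BZ}. The coefficient in $S_{-2}$ below is that of \cite{BW}, and the cylindrical rate is that of \cite{BZ}. The notion of depth is a form of the shielding in \cite{LUY}. Lemma~\ref{homog} adapts \cite{CGNP}. Proposition~\ref{split} follows the choice of height in \cite{S}, cf.~\cite{BH2}. Capillary hypersurfaces were brought into dihedral angle comparison by Gromov \cite{G} and Li \cite{Li}, and our treatment of corners is modelled on \cite{B,M}. Lemma~\ref{surface} extends the monotonicity formula of \cite{BH1}. The main new steps are the subdivision into sectors and the counting argument.

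\medskip\noindent
\textbf{Organization of the Paper}\ Ch.~\ref{spaces} introduces the class of spaces used in the descent. Ch.~\ref{two} constructs barriers and reduces Theorem 2 to dimension four. Ch.~\ref{three} treats dimension four. For Theorem 1, only Ch.~\ref{barsec} is needed from Ch.~\ref{two}.

\subsection{Weighted Spaces}\label{spaces}

We fix $n\ge4$. For a Riemannian manifold $(M^d,g)$, $2\le d\le n$, with a smooth function $\psi$, and for $N\in\{n,-2\}$, we set
\[
S_N=\scal-2\Delta\psi-\Big(1+\frac1{N-d}\Big)|\nabla\psi|^2,\qquad
\cS=\max\{S_n+n(n-1),\,S_{-2}\}.
\]
If $d=n$ we require $\psi=0$ and omit all terms containing $\psi$. A hypersurface with unit normal $\nu$ has mean curvature $H=\dv\nu$ and weighted mean curvature $H_\psi=H+\p_\nu\psi$. For boundaries, $\nu$ points outward. In all minimization problems, area is weighted by $e^\psi$. This is the ordinary area for $e^{2\psi/(d-1)}g$, so the following known results apply.
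\begin{itemize}
\item[(R1)] A locally minimizing integral $d$-cycle in a $(d+1)$-manifold is smooth outside a closed set, which is empty for $d\le6$. Let $K$ be a compact subset of the singular set and $0<s\le\rho$. Then an $s$-separated subset of $K$ has at most $C(\rho/s)^{d-6}$ points in any ball of radius $\rho$ \cite{CN,NV}.
\item[(R2)] Let $X^d$ be compact and oriented, $d\in\{3,4\}$. Each class in $H_{d-1}(X,\p X;\Z)$ is a sum of smooth compact connected oriented hypersurfaces which are minimal and stable with free boundary on $\p X$ \cite{Gr}.
\item[(R3)] Let $P^4$ have smooth boundary and let $\vartheta:\p P\to(0,\pi)$ be smooth. The functional $\mathrm{Area}(\p\Omega\setminus\p P)+\int_{\p\Omega\cap\p P}\cos\vartheta$ has minimizers with $\Omega$ prescribed outside a compact set, and sequences of local minimizers subconverge to local minimizers. For a local minimizer, the closure of $\p\Omega\setminus\p P$ is a minimal hypersurface, smooth up to its boundary on $\p P$. There its normal makes the angle $\vartheta$ with that of $\p P$ \cite{DM,CEL}.
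\end{itemize}

\begin{lemma}[\textbf{Descent}]\label{descent}
Let $\Sigma^d\subset M^{d+1}$ be two-sided with $H_\psi=0$. Let
\[
L=\Delta_\Sigma+\langle\nabla\psi,\nabla\,\cdot\,\rangle+\mathcal V,\qquad \mathcal V=|A|^2+\mathrm{Ric}(\nu,\nu)-\nabla^2\psi(\nu,\nu),
\]
be its Jacobi operator. Suppose $u>0$ and $Lu\le0$, and set $\psi'=\psi+\log u$.
\begin{itemize}
\item[(i)] $S_N(\Sigma,\psi')\ge S_N(M,\psi)$ for both values of $N$.
\item[(ii)] $S_{-2}(\Sigma,\psi')\ge|\nabla\psi'|^2-C$ on the part of $\Sigma$ in any given compact subset of $M$.
\item[(iii)] If $\Sigma$ meets $\p M$ orthogonally, with conormal $\eta$, and $\p_\eta u=A_{\p M}(\nu,\nu)\,u$, then $H_{\psi'}(\p\Sigma)=H_\psi(\p M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $X=\nabla^\Sigma\psi$, $Y=\nabla\log u$ and $m=N-d-1$. We insert the Gauss equation, the identity $\Delta_M\psi=\Delta_\Sigma\psi+H\p_\nu\psi+\nabla^2\psi(\nu,\nu)$ and $H=-\p_\nu\psi$ into $Lu\le0$. This gives
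\[
\scal_\Sigma-2\Delta\psi'-|X+Y|^2\ \ge\ S_N(M,\psi)+|A|^2+\frac{H^2}m+\frac{|X|^2}m+|Y|^2 .
\]
If $m=0$, the two fractions are absent and (i) follows. Otherwise $m>0$ or $m=-d-3$. Then $|A|^2+H^2/m\ge0$, and
\[
\frac{|X|^2}m+|Y|^2=\frac{|X+Y|^2}{m+1}+\frac m{m+1}\Big|Y-\frac Xm\Big|^2
\]
proves (i). It also proves (ii), since $m/(m+1)>1$ for $N=-2$ and $X$ is locally bounded on $M$. Finally, $H_{\p M}=H_{\p\Sigma}+A_{\p M}(\nu,\nu)$ gives (iii).
\end{proof}

\begin{definition}[\textbf{Spaces}]
A \textbf{space of depth} $D\in\R$ is an oriented $(M^d,g,\psi)$ without boundary, $4\le d\le n$, with a smooth proper function $b:M\to(-D,\infty)$, such that:
\begin{itemize}
\item[(i)] $M$ has an end $[t_0,\infty)\times T^{d-1}$ on which $g=\bar g+O(r^{-n})$, $\psi=(n-d)t+O(r^{-n})$ and $b=t+1/r$. Outside this end, $b$ is bounded above.
\item[(ii)] $\cS>0$ and $|db|<1$ on $M$.
\item[(iii)] $S_n+n(n-1)\ge c\,r^{-n-1/2}$ on the end, for some $c>0$.
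\end{itemize}
Its \textbf{deficit} $\mu(M)$ is the limit, as $R\to\infty$, of the mean value over $(T,\gamma)$ of
\[
h_R=R^n\big(H_\psi(T_R)-(n-1)\big).
\]
\end{definition}

We check that the limit exists. Put $e=(g-\bar g,\ \psi-(n-d)t)$. Let $\cL e$ and $\mathcal He$ be the linearizations of $S_n$ and of $H_\psi(T_r)$ at $e=0$. With the lapse $\mathsf n=|dt|^{-1}$, the Gauss and Riccati equations for the tori $T_r$ give
\begin{align*}
S_n={}&\scal_{T_r}-2\Delta_{T_r}\psi-\tfrac{n-d+1}{n-d}|\nabla^{T_r}\psi|^2-2\mathsf n^{-1}\big(\Delta_{T_r}\mathsf n+\langle\nabla^{T_r}\psi,\nabla^{T_r}\mathsf n\rangle\big)\\
&-2\p_\nu H_\psi-H_\psi^2-|A|^2-\tfrac1{n-d}(\p_\nu\psi)^2 .
\end{align*}
The first line linearizes to a divergence on $T$, and the second to $-2(\p_t+n)\mathcal He$. Denoting mean values over $T$ by a bar, we get
\begin{equation}\label{flux}
\p_t\big(r^n\,\overline{\mathcal He}\big)=-\tfrac12\,r^n\,\overline{\cL e}.
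\end{equation}
The quadratic remainders are $O(r^{-2n})$. Hence $S_n\ge-n(n-1)$ makes the bounded function $r^n\overline{\mathcal He}$ monotone up to an integrable error, and it converges. For $d=n$ we have $E=-|T|\,\mu/8\pi$.

\begin{lemma}[\textbf{Initial Space}]\label{initial}
Let $(M^n,g)$ be complete and oriented, with $\scal\ge-n(n-1)$ and a toroidal end. After a conformal change which alters $E$ arbitrarily little, there is a function $b$ such that $\{b>-D\}$ is a space of depth $D$ for every $D$.
\end{lemma}

\begin{proof}
For large $r$, the function $v_0=r^{-n}-r^{-n-1/2}$ satisfies $-\Delta v_0+nv_0\ge c\,r^{-n-1/2}$. Let $\chi$ be smooth, concave and nondecreasing, with $\chi(s)=s$ near $0$ and $\chi$ constant beyond a small value of $s$. Then $v=\chi(v_0)$ extends to $M$ by a positive constant, and $-\Delta v+nv>0$ everywhere. By Bernoulli's inequality, $g_\ve=(1+\ve v)^{4/(n-2)}g$ satisfies
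\[
(1+\ve v)^{\frac{n+2}{n-2}}\big(\scal(g_\ve)+n(n-1)\big)\ge\tfrac{4(n-1)}{n-2}\,\ve\,(-\Delta v+nv).
\]
The energy changes by at most $C\ve$. For large $r$ we have $|d(t+1/r)|<1$. By completeness, this function extends to a proper $b:M\to\R$ with $|db|<1$ which is bounded above outside the end.
\end{proof}

\section{Constructions on Minimal Hypersurfaces}\label{two}

This chapter lowers the dimension of a space along an extendable circle. There are three ingredients.
\begin{enumerate}
\item[(1)] \textbf{Barriers} confine minimizers to a thin layer around a flat subtorus at infinity.
\item[(2)] \textbf{Bumps} move the singular set of a minimizer beyond the depth of the space.
\item[(3)] \textbf{Translations} of the end let us choose a minimizer whose deficit is at least that of the ambient space.
\end{enumerate}
Throughout, $T'\subset T$ is a subtorus of codimension one, and $\theta:T\to T/T'=\R/\beta\Z$ is the projection, with $|d\theta|_\gamma=1$.

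\subsection{Barriers at Infinity}\label{barsec}

\begin{lemma}[\textbf{Barriers}]\label{barrier}
Let $M$ be a space and $0<a_+-a_-\le\beta$. There is an open subset $U$ of the end with
\[
\{r>r_1,\ a_-+Cr^{-n}<\theta<a_+-Cr^{-n}\}\subset U\subset\{a_-<\theta<a_+\},
\]
and a locally Lipschitz unit vector field $Y$ on $\overline U$ which is the outer normal along $\p U$ and has $\dv(e^\psi Y)<0$ almost everywhere. The constants $r_1,C$ depend only on $M$ and $a_+-a_-$.
\end{lemma}

\begin{proof}
Put $x=1/r$ and $\xi=\min\{\theta-a_-,a_+-\theta\}$. Define $Z$ on $[0,1]$ by $Z(0)=0$ and
\[
\frac{Z'}{\sqrt{1+Z'^2}}=p(x):=x^{n-1}(2-x).
\]
We have $p'>0$ on $(0,1]$ and $p(1)=1$. So the curve $\xi=Z(x)$, continued by the half-line $\{x=1,\ \xi\ge Z(1)\}$, is a convex $C^{1,1}$-curve $\Gamma$. Its dilations $\lambda\Gamma$ foliate the open quadrant and define a function $\lambda(\xi,x)$.

For $e=0$, the hypersurface $\{\lambda=1\}$ has $H_\psi=x^n(x^{1-n}p)'=-x^n$ on the curved part and $H_\psi=-(n-1)$ on the rest. Its second fundamental form is bounded. Dilations are local isometries of $\bar g$, so for the given data the level sets of $\lambda$ have $H_\psi\le-(x/\lambda)^n+Cx^n$. We take $U=\{\lambda<\lambda_0\}$ with $\lambda_0$ small, and $Y=\nabla\lambda/|\nabla\lambda|$. Near the points of $U$ where $\xi$ is not smooth we have $\lambda=x$.
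\end{proof}

Let $\phi$ be a $BV$-function which vanishes for large $r$. The divergence theorem for $|\phi|e^\psi Y$ gives
\begin{equation}\label{trace}
\int_{\p U}|\phi|\,e^\psi<\int_Ue^\psi|D\phi|\quad\text{unless $\phi=0$ on $U$.}
\end{equation}
Consider a cycle $V_0+\p\phi$, where $\phi$ is integer valued and $V_0$ has no mass in $\overline U$. By \eqref{trace}, setting $\phi=0$ on $U$ lowers its area unless $\phi$ vanishes there already. Hence \emph{minimizers avoid $U$}.

Suppose we use such barriers on both sides of a sheet $\{\theta=a\}$ of $V_0$ of multiplicity one. In a unit ball far out on this sheet, the minimizer is the boundary of an integer valued function. This function equals $0$ and $1$ on the two sides of a layer of thickness $Cr^{1-n}$. Its superlevel sets are minimizing, and all but one are trivial by the density estimates. The sheet itself has $H_\psi=O(r^{-n})$. By De Giorgi's theorem and Schauder estimates, the minimizer is therefore a graph of multiplicity one,
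\begin{equation}\label{graph}
\theta=a+z(t,y),\qquad y\in T',\qquad z=O(r^{-n}).
\end{equation}

\subsection{Shielding of the Singular Set}

\begin{proposition}[\textbf{Removal of Singularities}]\label{removal}
Let $V$ be a locally minimizing integral $d$-cycle in a space $M^{d+1}$ of depth $D$. Let $\Sigma$ be a component of its regular part, with $\psi'$ as in Lemma~\ref{descent}. Suppose that $D'<D$ and that $K=\mathrm{sing}\,V\cap\{b\ge-D'\}$ is compact.

Then there are $\tilde g,\tilde\psi,\tilde b$ on $\Sigma$, equal to $g|_\Sigma,\psi',b$ outside a compact subset of $M$, with $\cS(\tilde g,\tilde\psi)>0$ and $|d\tilde b|_{\tilde g}<1$, such that $\tilde b:\{\tilde b>-D'\}\to(-D',\infty)$ is proper.
\end{proposition}

\begin{proof}
We may assume $K\ne\emptyset$, so $d\ge7$.

\medskip\noindent
\textbf{Step 1 (Self-Similar Bumps)}\ We embed a compact neighborhood of $K$ in $M$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature vector. Let $\rho$ be the Euclidean distance to $K$. For $s=2^{-j}$, $j\ge0$, choose a maximal $s$-separated set $K_s\subset K$. With $a=d-5/2$ and $q_{s,p}(x)=|x-p|^2+s^2$ we set
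\[
G_k=\sum_s\sum_{p\in K_s}s^{a-3}\,q_{s,p}^{-(a+k)/2},\qquad k\ge0 .
\]
Summing over dyadic annuli about $x$ and using (R1), we see that level $s$ contributes at most $Cs^{1/2}\max\{s,\rho\}^{-7/2-k}$. Thus $G_k\le C\rho^{-3-k}$, and $G_0$ is smooth off $K$. For $\rho\le1$, one term with $s$ comparable to $\rho$ gives $G_k\ge c\rho^{-3-k}$.

On $\Sigma$, each $q=q_{s,p}$ has $|\nabla q|^2\le4q$ and $\Delta q\ge2d-C\sqrt q$. Hence
\[
-\Delta q^{-a/2}\ge a\,q^{-a/2-1}\big(\tfrac12-C\sqrt q\,\big).
\]
Let $G$ be the product of $G_0$ with a cut-off function which equals $1$ near $K$ and is supported in our neighborhood. On the part of $\Sigma$ in this neighborhood we obtain
\begin{equation}\label{G}
0\le G\le C\rho^{-3},\qquad|\nabla G|\le C\rho^{-4},\qquad-\Delta G\ge c\rho^{-5}-C ,
\end{equation}
and $G\ge c\rho^{-3}$ near $K$. Nothing will be changed outside this part.

\medskip\noindent
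\textbf{Step 2 (Curvature)}\ Put $\Phi=1+\ve^3G$, $\phi=\frac13\log\Phi$, $\tilde g=e^{2\phi}g|_\Sigma$ and $\tilde\psi=\psi'-(d-2)\phi$. The conformal transformation laws give
\begin{equation}\label{conf}
e^{2\phi}\tilde S_N=S_N-2\Delta\phi+\frac{2(d-2)}{N-d}\langle\nabla\psi',\nabla\phi\rangle-\frac{(d-2)(N-2)}{N-d}|\nabla\phi|^2 .
\end{equation}
For $N=-2$, the last two terms add up to at least $-\frac12|\nabla\psi'|^2-6|\nabla\phi|^2$. Also $-2\Delta\phi=-\frac23\Delta\Phi/\Phi+6|\nabla\phi|^2$. So Lemma~\ref{descent}(ii) and \eqref{G} yield
\[
e^{2\phi}\tilde S_{-2}\ge\tfrac12|\nabla\psi'|^2+c\min\{\ve^3\rho^{-5},\rho^{-2}\}-C_0,
\]
with constants independent of $\ve\le1$. For small $\ve$ this is positive where $\rho\le\ve^{2/3}$, and also where $|\nabla\psi'|^2>2C_0$.

At the remaining points, $|\nabla\psi'|$ is bounded, $|\nabla\phi|\le C\ve^{1/3}$ and $-\Delta\phi\ge-C\ve^3$. There \eqref{conf} gives $e^{2\phi}\tilde S_N\ge S_N-C\ve^{1/3}$ for both $N$. Now $\cS(\Sigma,\psi')\ge\cS(M,\psi)$ has a positive lower bound on our compact neighborhood, and $\phi\ge0$. So $\cS(\tilde g,\tilde\psi)>0$ for small $\ve$.

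\medskip\noindent
\textbf{Step 3 (Depth)}\ Fix such an $\ve$. Near $K$ we have $e^\phi\ge c\ve/\rho$ and $|\nabla\phi|\le C/\rho$. Thus $|d\phi|_{\tilde g}$ is bounded, while $\phi\to\infty$ at $K$. We take $\tilde b=b-\ve'\phi$ with $\ve'>0$ small.
\end{proof}

\subsection{Splitting off an Extendable Circle}

\begin{lemma}[\textbf{Homogeneous Ends}]\label{homog}
Let $n\ge5$. The end of a space can be modified, with an arbitrarily small change of $\mu$, so that we again have a space and $e=(2\ell(t)\,dt^2,0)$ for large $r$.
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed cut-off function of $r/R$, with $\chi=1$ for $r\le R$ and $\chi=0$ for $r\ge2R$. Put
\[
q=\chi\,\cL e-\cL(\chi e)+(1-\chi)\,r^{-n-1/2}.
\]
Then $q-\bar q=O(R^{-n})$ is supported in $\{R\le r\le2R\}$. The formula for $S_n$ in Ch.~\ref{spaces} gives
\[
\cL(2\ell(t)\,dt^2,0)=2(n-1)(\ell'+n\ell),\qquad \cL(r^2B,0)=r^{-2}\dv_\gamma\dv_\gamma B
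\]
for any family $B(t)$ of trace free symmetric tensors on $T$.

Solve $2(n-1)(\ell'+n\ell)=\bar q$ with $\ell=0$ for $r\le R$. Then $\ell=O(r^{-n})$ uniformly in $R$. Let $B$ be the trace free part of $\frac{d-1}{d-2}\,r^2\,\nabla_\gamma^2\Delta_\gamma^{-2}(q-\bar q)$. The operator $\nabla_\gamma^2\Delta_\gamma^{-2}$ is bounded on $L^\infty$ and commutes with derivatives, so $r^2B=O(R^{2-n})$.

The perturbation $e'=\chi e+(2\ell\,dt^2+r^2B,0)$ satisfies
\[
\cL e'=\chi\,\cL e+(1-\chi)\,r^{-n-1/2}\ge c\,r^{-n-1/2}\qquad\text{for }r\ge R .
\]
This dominates the quadratic remainder $O(r^{4-2n})$ because $n\ge5$. The condition $|db|<1$ persists because $e'=O(r^{2-n})$. By \eqref{flux}, the change of $\mu$ tends to zero as $R\to\infty$.
\end{proof}

\begin{proposition}[\textbf{Splitting}]\label{split}
Let $M^d$, $d\ge5$, be a space of depth $D$ to which $\theta$ extends. Let $D'<D$ and $\mu'<\mu(M)$. Then there is a space of dimension $d-1$, depth $D'$ and deficit greater than $\mu'$, with torus $T'$. As a manifold it is a hypersurface of $M$ whose end is a graph \eqref{graph}.
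\end{proposition}

\begin{proof}
By Lemma~\ref{homog} we may assume that the end is homogeneous. Then the constant field $\p_\theta\perp T'$ preserves $g$ and $\psi$ for large $r$. We decrease $D$ slightly and discard components, so that $M$ is the interior of a connected manifold with smooth compact boundary to which all data extend.

\medskip\noindent
\textbf{Step 1 (Choice of the Height)}\ Consider all integral cycles in $M$ which are dual to $d\theta/\beta$ and agree on $\{r>R\}$ with $\{\theta=a\}$ for \emph{some} $a$. Let $V_R$ minimize the area in $\{r<R+1\}$ among them. By Ch.~\ref{barsec}, $V_R$ is a graph \eqref{graph} on $\{r_1\le r\le R/2\}$, with $r_1$ and all bounds independent of $R$. Comparison with a fixed representative then bounds its area on compact sets. So a subsequence converges, as currents and as varifolds, to a locally minimizing cycle $V$ whose end is a graph \eqref{graph}. Let $\Sigma$ be the component of its regular part which contains this end.

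Let $X$ be a vector field which equals $\p_\theta$ for large $r$ and otherwise has compact support. For large $R$, its flow maps $V_R$ to competitors and changes the area only in a fixed compact set. Hence the flow does not decrease the area of $V$.

Put $f_0=\langle\p_\theta,\nu\rangle=r(1+O(r^{2-2n}))$, so that $Lf_0=0$ on the end. Let $f$ be a locally Lipschitz function on $\Sigma$ which equals $f_0$ for $r\ge\rho$ and otherwise has compact support. The second variation along flows as above gives
\begin{equation}\label{strong}
\int_{\Sigma\setminus\{r>\rho\}}\big(|\nabla f|^2-\mathcal Vf^2\big)e^\psi-\int_{\Sigma\cap\{r=\rho\}}f_0\,\p_\eta f_0\,e^\psi\ \ge\ 0 .
\end{equation}
Indeed, for smooth $f=\langle X,\nu\rangle$ the left side is the second variation $-\int fLf\,e^\psi$, and the general case follows by approximation.

\medskip\noindent
\textbf{Step 2 (The New Weight)}\ Exhaust $\Sigma$ by smooth compact connected domains $\Sigma_j$ which meet the end in $\{r\le R_j\}$. By stability and domain monotonicity, $-L$ has positive first Dirichlet eigenvalue on $\Sigma_j$. So there are positive solutions of $Lu_j=0$ with $u_j=f_0$ on $\{r=R_j\}$ and $u_j=0$ on the rest of $\p\Sigma_j$.

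On the end, $v_j=u_j/f_0$ solves $\dv(f_0^2e^\psi\nabla v_j)=0$. Its flux $\int_{\{r=\rho\}}f_0^2e^\psi\p_\eta v_j$ is independent of $\rho$. It equals the left side of \eqref{strong} for $f=u_j$ and $\rho=R_j$, so it is nonnegative. Hopf's lemma then shows that $\min v_j\le1$ on $\{r=r_1\}$, where $r_1$ is fixed and large. By Harnack's inequality, the $u_j$ are locally bounded. The supersolution $r^{-n}-r^{-n-1}$ gives $|v_j-1|\le Cr^{-n}$.

In the limit we get $u>0$ with $Lu=0$, such that $v=u/f_0=1+O(r^{-n})$ has flux $\mathcal F\ge0$.

\medskip\noindent
\textbf{Step 3 (The New Deficit)}\ In the coordinates $(t,y)$, and up to errors $O(r^{2-2n})$, we have
\[
g|_\Sigma=(1+2\ell)\,dt^2+r^2\gamma|_{T'},\qquad \psi'=\psi+\log u=(n-d+1)t+\log v .
\]
So the level tori of $\Sigma$ have $H_{\psi'}=H_\psi(T_r)+\p_\eta v+O(r^{2-2n})$. Therefore the deficit of $\Sigma$ is $\mu(M)+\mathcal F/|T'|$. Lemma~\ref{descent}(i) and Proposition~\ref{removal} show that $\{\tilde b>-D'\}\subset\Sigma$ is the required space.
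\end{proof}

\section{From Sectors to the Global Inequality}\label{three}

We now fix a four-dimensional space $M$, a subtorus $T'=T^2$ and the coordinate $\theta\in\R/\beta\Z$. No circle is assumed to extend. The argument has three parts.
\begin{enumerate}
\item[(1)] \textbf{Cutting} divides $M$ into sectors which share both the angle $2\pi$ and the deficit.
\item[(2)] \textbf{Doubling and descent} bound the deficit of a sector in which some circle of $T^2$ survives.
\item[(3)] \textbf{Counting} shows that all but boundedly many sectors are of this kind.
\end{enumerate}

\subsection{Sectors and Capillary Cuts}

\begin{definition}[\textbf{Sectors}]
A \textbf{sector} of width $w$, opening $\varphi\in(0,\pi]$ and depth $D$ is a relatively closed domain $P\subset\{b>-D\}$, possibly disconnected, with smooth relative boundary $W$. It is equipped with a metric which equals $g$ for large $r$, and with a smooth function $\alpha:W\to[\varphi,\pi]$. We require:
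\begin{itemize}
\item[(i)] For large $r$, $P=\{a_-+z_-\le\theta\le a_++z_+\}$, where $a_+-a_-=w$ and $z_\pm(t,y)=O(r^{-n})$. There $\alpha=\pi$ on the lower face and $\alpha=\varphi$ on the upper face.
\item[(ii)] In the metric of $P$ we have $\cS>0$ and $|db|<1$ on $P$, and $H_\psi\ge|d\alpha|$ on $W$.
\end{itemize}
The sector is \textbf{good} if $H_1(T^2;\Q)\to H_1(P;\Q)$ is not zero.
\end{definition}

The depth of a sector never exceeds that of $M$. Let $c_R^\pm(y)=-R^{n-1}\langle\nabla t,\nu_W\rangle$, evaluated at the point of the respective face over $(\log R,y)$. These functions are bounded. They measure how far the angle between $T_R$ and $W$ is from a right angle. We set
\[
\mathfrak m_R(P)=\int_{[a_-,a_+]\times T^2}h_R\,d\theta\,dy+\int_{T^2}(c_R^++c_R^-)\,dy .
\]
If two sectors share a face for large $r$, the terms from that face cancel. So $\mathfrak m_R$ is additive.

\begin{proposition}[\textbf{Cutting}]\label{cut}
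Let $\ve>0$ and $D'<D$.
\begin{itemize}
\item[(i)] If $M$ has depth $D$, it contains two sectors of width $\beta/2$, opening $\pi$ and depth $D'$.
\item[(ii)] A sector $P$ of width $w$, opening $\varphi$ and depth $D$ contains two sectors of width $w/2$, opening at most $\varphi/2+\ve$ and depth $D'$.
\end{itemize}
In both cases the two sectors have disjoint interiors, and for large $r$ they cover $M$, respectively $P$.
\end{proposition}

\begin{proof}
Fix $D_1\in(D',D)$. For (i), let $\Omega_0$ be a set of locally finite perimeter which equals $\{0<\theta<\beta/2\}$ on the end. Minimize the perimeter among sets which agree with $\Omega_0$ where $r>R$ or $b<-D_1$, and let $R\to\infty$. By (R1) and Ch.~\ref{barsec}, the limit and its complement define sectors of depth $D'$ with $H_\psi=0$ and $\alpha\equiv\pi$. We turn to (ii).

\medskip\noindent
\textbf{Step 1 (The Cut)}\ Let $a$ be the midpoint of $[a_-,a_+]$, and let $\Omega_0\subset P$ equal $\{\theta<a\}$ on the end. We use the functional of (R3) with
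\[
\vartheta=\alpha-\varphi/2\in[\varphi/2,\ \pi-\varphi/2].
\]
We minimize it among sets which agree with $\Omega_0$ where $r>R$ or $b<-D_1$.

To confine the minimizers we adapt Lemma~\ref{barrier}. Take $\xi=a-\theta$ and replace $\lambda$ by $(1+\chi(\xi))\lambda$. Here $\chi\ge0$ is smooth, vanishes for $\xi\le w/4$, and has $\chi'(w/2)>0$. For small $\lambda_0$ we have $\lambda=x$ wherever $\chi\ne0$ in $U$. The new level sets have $H_\psi\le-(n-1)+Cx<0$ there. On the lower face,
\[
\langle Y,\nu_W\rangle\ge x\chi'/(1+\chi)-Cx^2>0,\qquad \cos\vartheta=-\cos(\varphi/2)\le0 .
\]
So \eqref{trace} holds with $\p U\setminus W$ in place of $\p U$, and adding $U$ to a set does not increase the boundary term of the functional. Hence every minimizer contains $U$. On the upper face $\cos\vartheta=\cos(\varphi/2)\ge0$, and the same argument applies to the complement.

Letting $R\to\infty$, we get a local minimizer $\Omega$ in $P\cap\{b>-D_1\}$. By (R3) it is bounded by a smooth hypersurface $\Sigma$ with $H_\psi=0$. For large $r$, $\Sigma$ is a graph \eqref{graph} and does not meet $W$.

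On $\p\Omega$ we keep the function $\alpha$ along $W$ and use the constant $\varphi/2$ along $\Sigma$. On the boundary of $P\setminus\Omega$ we use $\alpha-\varphi/2$ along $W$ and the constant $\pi$ along $\Sigma$. Both domains then satisfy the conditions for a sector of opening $\varphi/2$, except for the corner $K=\Sigma\cap W$. In both cases, \emph{the angle between the two outer normals along $K$ equals the jump of the boundary function}.

\medskip\noindent
\textbf{Step 2 (Strictness at the Corner)}\ We treat either of the two domains and work near $\{b\ge-D'\}$, where $K$ is compact. Let $s_1,s_2$ be the signed distances to smooth extensions of its two faces, negative inside. Let $\alpha_1,\alpha_2$ be the boundary functions, extended constantly along normals. From now on $\vartheta=|\alpha_1-\alpha_2|\in(0,\pi)$.

Along $K$, the function $s_1+s_2$ has derivative $1+\cos\vartheta>0$ in both outer normal directions. We cut it off, and away from $K$ we add large multiples of cut-off versions of $s_1$ and $s_2$. This gives a function $\zeta$ which vanishes for large $r$ and has $\p_\nu\zeta\ge0$ on both faces, strictly along $K$.

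Multiplying the metric by $e^{2\ve'\zeta}$ preserves angles. It turns $H_\psi-|d\alpha|$ into $e^{-\ve'\zeta}(H_\psi-|d\alpha|+3\ve'\p_\nu\zeta)$. For small $\ve'>0$ the other conditions persist. So we may assume that the weighted mean curvatures $H_i$ of the faces satisfy $H_i\ge|d\alpha_i|+c$ along $K$, with $c>0$.

\medskip\noindent
\textbf{Step 3 (Rounding)}\ Let $m$ be smooth and convex, with $m(x)=\max\{x,0\}$ for $|x|\ge1$ and $m''>0$ on $(-1,1)$. For small $\delta>0$ we put
\[
F=s_2+\delta\,m\Big(\frac{s_1-s_2}\delta\Big),\qquad
\lambda=m'\Big(\frac{s_1-s_2}\delta\Big),\qquad
q\,e^{i\alpha}=\lambda e^{i\alpha_1}+(1-\lambda)e^{i\alpha_2},
\]
where $q>0$ and $\alpha$ lies between $\alpha_1$ and $\alpha_2$. Near $K$ we replace the domain by its smooth subdomain $\{F\le0\}$. This changes it only within distance $C\delta$ of $K$. We have
\[
dF=\lambda\,ds_1+(1-\lambda)\,ds_2,\qquad d\lambda=\delta^{-1}m''\,(ds_1-ds_2).
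\]
Up to relative errors $C\delta$, we have $|dF|=q$, and the part of $ds_1-ds_2$ tangent to $\{F=0\}$ has norm $\sin\vartheta/q$. Moreover $|\p\alpha/\p\lambda|=\sin\vartheta/q^2$. So the terms containing $d\lambda$ contribute the same amount
\[
B=\delta^{-1}m''\,\sin^2\vartheta/q^3
\]
to $H_\psi$ and to the triangle inequality bound for $|d\alpha|$, up to relative errors $C\delta$. All other terms depend in a uniformly Lipschitz way on $\lambda$ and on the point. For $\lambda=1$ and $\lambda=0$ they reduce to the values on the two faces. Hence, for small $\delta$,
\[
H_\psi-(1-\ve)|d\alpha|\ \ge\ \tfrac\ve2B+c-C\lambda(1-\lambda)-C\delta
\]
on the rounded part. Where $C\lambda(1-\lambda)\ge c/2$, the factor $m''$ is bounded below and $B$ is of order $1/\delta$. So the right side is positive everywhere for small $\delta$.

Finally we replace $\alpha$ by $\pi-(1-\ve)(\pi-\alpha)$. We obtain a sector of opening at most $\varphi/2+\pi\ve$, and $\ve$ was arbitrary.
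\end{proof}

\subsection{Doubling of Sectors}

Doubling turns the boundary inequality of a sector into an interior curvature inequality, which Lemma~\ref{descent} passes on to all slices.

\begin{lemma}[\textbf{Doubling}]\label{double}
Let $P$ be a good sector of width $w$, opening $\varphi$ and depth $D$. Let $D'<D$ and $\mu<\limsup_R\mathfrak m_R(P)/(w|T^2|)$. For a sequence $R\to\infty$ there are compact oriented weighted four-manifolds $X$, with $\p X=\p_0X\sqcup\p_1X$ and $\p_0X\cong S^1\times T^2$, and one-forms $\omega$ on $X$, such that:
\begin{itemize}
\item[(i)] $\cS>2|d\omega|$ on $X$, and $H_\psi>n-1+\mu R^{-n}$ on $\p_0X$.
\item[(ii)] $\dist(\p_0X,\p_1X)>\log R+D'-1$.
\item[(iii)] A closed curve $\Gamma\subset\p_0X$ of class $(p,q)\in\Z\times H_1(T^2;\Z)$ has $|\int_\Gamma\omega|=2|p|(\pi-\varphi)$. Its length is at least $(1-o(1))\,2wR$ if $p\ne0$, and at least $(1-o(1))\,R\sys T^2$ if $q\ne0$.
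\item[(iv)] Some class in $H^1(X;\Z)$ is nonzero on $\p_0X$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1 (Averaging the Deficit)}\ Choose $\eta>0$ and a sequence $R\to\infty$ with $\mathfrak m_R(P)\ge\big((\mu+\eta)w+2\eta\big)|T^2|$. On the flat slab $[a_-,a_+]\times T^2$ we solve
\[
\Delta_\gamma v=h_R-\mu_R,\qquad \p_\nu v=\eta-c_R^\pm,\qquad\int v=0 .
\]
The solvability condition fixes the constant $\mu_R$ and gives $\mu_R\ge\mu+\eta$.

The $C^j(\gamma)$-norms of $h_R$ and $c_R^\pm$ are at most $CR^j$. So Schauder estimates give $\|v\|_{C^{j,1/4}}\le CR^{j-3/4}$ for $j=1,2,3$. We extend $v$ smoothly beyond the slab with the same bounds. Over the distance $CR^{-n}$ to the actual faces of $P$, the equations then hold up to $o(1)$.

Put $F=t-\log R-R^{2-n}v$. The displacement $R^{2-n}v$ is at most $CR^{9/4-n}$. Its first two derivatives, measured in $\bar g$, are at most $CR^{5/4-n}$. For $e=0$ all tori $T_r$ have $H_\psi=n-1$. So the nonlinear errors in the mean curvature of $\{F=0\}$ are at most $CR^{7/2-2n}=o(R^{-n})$. We obtain
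\[
H_\psi(\{F=0\})=n-1+R^{-n}\big(h_R-\Delta_\gamma v+o(1)\big)>n-1+\mu R^{-n},
\]
and, along $W\cap\{F=0\}$,
\[
\p_\nu F=R^{1-n}\big(-c_R^\pm-\p_\nu v+o(1)\big)<0 .
\]

We now fix $R$. The rest of the construction takes place near the compact set $\{F\le0,\ b\ge-D_1\}$, where $D'<D_1<D$ and $F$ is extended negatively to the interior. A small conformal change makes the inequality $H_\psi>|d\alpha|$ strict on this part of $W$. It preserves all other strict inequalities.

\medskip\noindent
\textbf{Step 2 (The Collar)}\ We join two copies of $P$ by a collar $W\times[-\delta,\delta]$ with coordinate $s$, using normal coordinates along $W$. Put $\tau=(\delta^2-s^2)/2\delta$. On the collar we define
\[
g=ds^2+g_W+2\tau A_W,\qquad f=f|_W+\tau\,\p_\nu f\quad\text{for }f=\psi,\,F,\,b .
\]
These data are $C^{1,1}$ across $s=\pm\delta$. Let $\varsigma=s/\delta$ on the collar and $\varsigma=\mp1$ on the two copies. We set $\omega=\alpha\,d\varsigma$.

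Since $\tau''=-1/\delta$, the following hold on the collar, up to terms which stay bounded as $\delta\to0$:
\[
S_N=\frac{2H_\psi(W)}\delta,\qquad|d\omega|=\frac{|d\alpha|}\delta,\qquad
H_\psi(\{F=0\})=-\frac{\p_\nu F}\delta\cdot\frac{|\nabla^WF|^2}{|\nabla F|^3}.
\]
The first identity holds for both $N$. So (i) holds on the collar for small $\delta$. Also $|db|<1$ there, because $|\tau'|\le1$.

We mollify $g,\psi,F,b,\varsigma$ in the variable $s$ near $s=\pm\delta$. The expressions $S_N-2|d\omega|$ and $H_\psi(\{F=0\})$ are affine in $\varsigma'\ge0$ and in the second derivatives of $g,\psi,F$, with continuous coefficients. Near each point of a junction, the inequality for $\cS$ holds on both sides with the same $N$. Hence the strict inequalities survive a sufficiently fine mollification.

\medskip\noindent
\textbf{Step 3 (Topology)}\ Let $X=\{F\le0,\ b\ge-D_2\}$, where $D_2\in(D',D_1)$ and $-D_2$ is a regular value of $b$. Let $\p_0X=\{F=0\}$. Then $|db|<1$ gives (ii).

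Near $\p_0X$ the function $\alpha$ is locally constant. The $S^1$-factor crosses the collar once where $\alpha=\varphi$, and once in the opposite direction where $\alpha=\pi$. This gives the periods of $\omega$. The length bounds follow by folding $\p_0X$ onto the slab. Since $P$ is good, a class as in (iv) is obtained by pulling back under the folding map $X\to P$.
\end{proof}

\subsection{The Deficit of Good Sectors}

\begin{lemma}[\textbf{Surfaces}]\label{surface}
There is a constant $C_n$ with the following property. Let $(Z,g,\psi)$ be a compact connected oriented surface with $\p Z=\p_0Z\sqcup\p_1Z$ and $\p_0Z\ne\emptyset$. Let $\omega$ be a one-form and $0<\ve\le1$. Assume
\[
\cS\ge2|d\omega|,\qquad H_\psi\ge n-1+\ve\ \text{ on }\p_0Z,\qquad\dist(\p_0Z,\p_1Z)>C_n-\tfrac1n\log\ve .
\]
Then $Z$ is a disc, $\Theta:=2\pi-|\int_{\p Z}\omega|$ is positive, and
\[
\ve\le\frac12\Big(\frac{2\Theta}{n\,|\p Z|}\Big)^n .
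\]
All lengths and integrals here are unweighted.
\end{lemma}

\begin{proof}
Let $\rho=\dist(\cdot,\p_0Z)$. Put $l=\dist(\p_0Z,\p_1Z)$ if $\p_1Z\ne\emptyset$, and $l=\max\rho$ otherwise.

We use the Fiala--Hartman theory of parallel curves, see \cite[Ch.~4]{SST} and \cite[Sect.~2]{BH1}. It applies equally to a finite union of boundary circles. For almost every $s\in(0,l)$, the curve $\{\rho=s\}$ is piecewise smooth. Its length agrees almost everywhere with a function $\Lambda(s)$ such that $\Lambda(s)-Cs$ is nonincreasing. Moreover, $-\Lambda'(s)$ is at least the total geodesic curvature of this curve as the boundary of $\{\rho>s\}$, angles included.

\medskip\noindent
\textbf{Step 1 (A Differential Inequality)}\ Let $\mathsf K$ be the Gauss curvature, and put
\[
J(s)=\int_{\p_0Z}H_\psi+\int_{\{\rho<s\}}(\mathsf K-\Delta\psi).
\]
Each component of $\{\rho\le s\}$ has at least two boundary circles, so its Euler characteristic is at most zero. The Gauss--Bonnet and divergence theorems thus give $-\Lambda'\ge J-\int_{\{\rho=s\}}|\nabla\psi|$.

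For a number $f\ge0$, we complete the square in each of the two alternatives of $\cS\ge2|d\omega|$. This gives
\[
\mathsf K-\Delta\psi-f|\nabla\psi|+f^2\ \ge\ p(f)+|d\omega|,
\]
where
\[
p(f)=\min\Big\{\frac n{2(n-1)}\big(f^2-(n-1)^2\big),\ \frac{f^2}3\Big\}.
\]
Consequently, if $f(s)\ge0$ solves $f'=p(f)$, then $I=J-f\Lambda$ satisfies
\begin{equation}\label{mono}
I'\ge fI+\int_{\{\rho=s\}}|d\omega| .
\end{equation}
This holds in the sense of distributions, since the singular part of $\Lambda'$ is nonpositive.

\medskip\noindent
\textbf{Step 2 (The Depth is not Reached)}\ Take $f(0)=n-1+\ve$. Since $p(f)\ge\min\{n(f-n+1),f^2/3\}$, this solution blows up at a time $s_*\le C_n-\frac1n\log\ve$. This defines $C_n$.

We have $I(0)\ge0$, so \eqref{mono} gives $\Lambda\le J/f$. If $s_*<l$, then $\Lambda(s)\to0$ as $s\uparrow s_*$. This contradicts the relative isoperimetric inequality on $Z$, because the areas on both sides of $\{\rho=s\}$ stay bounded below. So $l\le s_*$, and therefore $\p_1Z=\emptyset$.

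\medskip\noindent
\textbf{Step 3 (The Sharp Bound)}\ Now take
\[
f=(n-1)\tanh\frac{n(l-s)}2,\qquad G=\Big(\cosh\frac{n(l-s)}2\Big)^{2(n-1)/n}\ge1 .
\]
Then $f'=p(f)$ and $G'=-fG$. Also $J(l)=2\pi\chi(Z)$. Integrating \eqref{mono} gives
\[
0<G(0)\,\big(n-1+\ve-f(0)\big)\,|\p Z|\le2\pi\chi(Z)-\int_Z|d\omega| .
\]
So $Z$ is a disc, and the right side is at most $\Theta$ by Stokes' theorem. Put $x=\cosh^{-2}(nl/2)$. Then $n-1-f(0)\ge(n-1)x/2$, and Young's inequality yields
\[
\ve\le\frac\Theta{|\p Z|}\,x^{\frac{n-1}n}-\frac{n-1}2\,x\le\frac12\Big(\frac{2\Theta}{n|\p Z|}\Big)^n.\qedhere
\]
\end{proof}

\begin{proposition}[\textbf{Good Sectors}]\label{good}
Let $P$ be a good sector of width $w$, opening $\varphi$ and depth $D$. Put $\kappa=\max\{\varphi/w,\ 2\pi/\sys T^2\}$. Then
\[
\limsup_{R\to\infty}\frac{\mathfrak m_R(P)}{w\,|T^2|}\ \le\ \max\Big\{\frac12\Big(\frac{2\kappa}n\Big)^n,\ e^{n(C_n+1-D)}\Big\}.
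\]
\end{proposition}

\begin{proof}
Otherwise choose $\mu$ strictly between the two sides, and $D'<D$ with $\mu>e^{n(C_n+1-D')}$. Let $X$ be given by Lemma~\ref{double}. For a hypersurface $Y\subset X$ we write $\p_iY=Y\cap\p_iX$.

We apply (R2) to the dual of the class in (iv). One component $Y^3$ has $[\p_0Y]\ne0$ in $H_2(\p_0X)$. Since $\p_0X$ is a torus, there are $\zeta_1,\zeta_2\in H^1(\p_0X;\Z)$ with $\int_{\p_0Y}\zeta_1\wedge\zeta_2\ne0$. We restrict them to $\p_0Y$ and extend them by zero to $\p_1Y$.

By duality, the image of $H^1(Y;\Q)$ in $H^1(\p Y;\Q)$ equals its own annihilator under the cup product. So $\zeta_1$ and $\zeta_2$ cannot both annihilate this image. Hence there are $\zeta\in H^1(Y;\Z)$ and $i\in\{1,2\}$ with $\int_{\p_0Y}\zeta\wedge\zeta_i\ne0$.

We give $Y$ the weight of Lemma~\ref{descent}, using the first eigenfunction of its free boundary stability form. Then we apply (R2) in $Y$ to the dual of $\zeta$. We find a connected surface $Z$ with $\int_{\p_0Z}\zeta_i\ne0$, and we give it a weight in the same way.

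By Lemma~\ref{descent}(i),(iii) and Lemma~\ref{double}(i),(ii), the surface $Z$ satisfies the assumptions of Lemma~\ref{surface} with $\ve=\mu R^{-n}$. So $Z$ is a disc. Its boundary has a class $(p,q)\ne0$, and there are two cases.
\begin{itemize}
\item If $q\ne0$, then $\Theta\le2\pi$ and $|\p Z|\ge(1-o(1))\,R\sys T^2$.
\item If $p\ne0$, then $\Theta\le2\varphi$ and $|\p Z|\ge(1-o(1))\,2wR$.
\end{itemize}
In both cases $\Theta/|\p Z|\le(1+o(1))\,\kappa/R$. Letting $R\to\infty$ gives $\mu\le\frac12(2\kappa/n)^n$, a contradiction.
\end{proof}

\subsection{Counting and Assembly}

The next lemma is the reason for working in dimension four.

\begin{lemma}[\textbf{Counting}]\label{count}
Consider finitely many sectors of depth $D$ with disjoint interiors. At most $2b_2+2$ of them are not good, where $b_2=\dim H_2(\{b>-D\};\Q)$.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_m$ be the sectors which are not good. We order them so that the midpoints of their $\theta$-intervals satisfy $\theta_1<\dots<\theta_m<\theta_1+\beta$. Let $\Gamma,\Gamma'\subset T^2$ be circles which meet transversally in one point. For large $t$, both $\{t\}\times\{\theta_i\}\times\Gamma$ and $\{t\}\times\{\theta_i\}\times\Gamma'$ bound rational chains in the interior of $P_i$.

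For even $i$, let $B_i$ be a locally finite $2$-cycle in the interior of $P_i$, consisting of a compact chain and a half-cylinder $[t_1,\infty)\times\{\theta_i\}\times\Gamma'$. Choose $t_2>t_1$ beyond all these compact chains. For odd $i$, let $A_i$ be a compact $2$-chain in the interior of $P_i$ with boundary $\{t_2\}\times\{\theta_i\}\times\Gamma$. For $1\le j\le(m-1)/2$ we form the compact cycles
\[
\mathcal C_j=A_{2j-1}-A_{2j+1}+\{t_2\}\times[\theta_{2j-1},\theta_{2j+1}]\times\Gamma .
\]
The chains $A_i$ are disjoint from all $B_{2l}$. The annulus in $\mathcal C_j$ meets $B_{2j}$ transversally in one point and misses every other $B_{2l}$. So $\mathcal C_j\cdot B_{2l}=\pm\delta_{jl}$. Hence the $\mathcal C_j$ are linearly independent in homology, and $\lfloor(m-1)/2\rfloor\le b_2$.
\end{proof}

\begin{theorem}[\textbf{Four-Dimensional Spaces}]\label{four}
Put $\sigma=\min\{\beta,\sys T^2\}$ and $\mu_*=\frac12\big(\frac{4\pi}{n\sigma}\big)^n$. If the depth $D$ of $M^4$ satisfies $e^{n(C_n+1-D)}<\mu_*$, then $\mu(M)\le\mu_*$.
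\end{theorem}

\begin{proof}
Fix $D'<D$ such that $e^{n(C_n+1-D')}<\mu_*$ and $-D'$ is a regular value of $b$. Then $b_2=\dim H_2(\{b>-D'\};\Q)$ is finite. Fix also $t_1>-D'$ such that $\{b>t_1\}$ lies in the end of $M$.

Let $\ve\in(0,1)$ and $k\ge1$. Repeated use of Proposition~\ref{cut} gives $2^k$ sectors $P_i$ of depth $D'$ and width $w=2^{-k}\beta$, with openings at most $(1+\ve)\,2^{-k}\cdot2\pi$. Their interiors are disjoint, and they cover $M$ for large $r$. Each of them has $\kappa\le(1+\ve)\,2\pi/\sigma$. By additivity,
\[
\mu(M)=\lim_{R\to\infty}2^{-k}\sum_i\frac{\mathfrak m_R(P_i)}{w\,|T^2|}.
\]

If $P_i$ is good, Proposition~\ref{good} bounds the upper limit of its summand by $(1+\ve)^n\mu_*$.

For arbitrary $i$, the set $P_i\cap\{b>t_1\}$ is a sector of depth $-t_1$, with the same $\mathfrak m_R$ for large $R$. It is good, because it lies in the end of $M$. So Proposition~\ref{good} bounds the upper limit of its summand by
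\[
C=\max\{2^n\mu_*,\ e^{n(C_n+1+t_1)}\},
\]
which is independent of $k$. Lemma~\ref{count} now gives
\[
\mu(M)\le(1+\ve)^n\mu_*+(2b_2+2)\,C\,2^{-k}.
\]
We let $k\to\infty$ and then $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorems 1 and 2]
If $M$ is not orientable, we pass to its orientation cover and choose one of the two lifts of the end. Define $\sigma$ and $\mu_*$ from $T^2\subset T^3$ as in Theorem~\ref{four}. For a product $T^3=S^1\times T^2$ we have $\sigma=\sys T^3$.

Suppose that $E<-|T|\mu_*/8\pi$. By Lemma~\ref{initial} there is an $n$-dimensional space with deficit greater than $\mu_*$, whose depth $D$ satisfies $e^{n(C_n+1-D)}<\mu_*$.

Choose subtori $T=T^{n-1}\supset T^{n-2}\supset\dots\supset T^3$. Each projection $T^j\to T^j/T^{j-1}$ is the restriction of a homomorphism from $T$ to the circle which factors through $T/T^3$. By assumption these homomorphisms extend over $M$. They therefore extend over each hypersurface produced by Proposition~\ref{split}, after a homotopy on its end.

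So we can apply Proposition~\ref{split} $n-4$ times, keeping both strict inequalities. We arrive at a four-dimensional space with torus $T^3$ which contradicts Theorem~\ref{four}.
\end{proof}

\end{document}
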